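\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Co}{\mathbb{C}}
\newcommand{\Di}{\mathbb{D}}
\newcommand{\m}{\mathfrak{m}}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\newtheorem{Th}{Theorem}[section]
\newtheorem{Lm}[Th]{Lemma}
\newtheorem{Cor}[Th]{Corollary}
\newtheorem{Prop}[Th]{Proposition}
\newtheorem{Rem}[Th]{Remark}
\title{SOLVABLE EXTENSIONS OF LINEAR COVERINGS\\ AND HOLOMORPHIC CONVEXITY}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We construct a smooth projective surface $M$, generically finite over a
product of two curves, such that the covering $M'$ induced by the bidisc is
holomorphically convex but the maximal metabelian covering of $M'$ is not.
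Thus the linear Shafarevich theorem does not survive an extension of the
covering group by a solvable group of length two. The obstruction is an
explicit representation by integer triangular $2\times 2$ matrices which comes
from the Schwarz lemma. We also prove that such an obstruction cannot occur if
the product is replaced by a single curve.
\end{abstract}

\section{Introduction.}

{\bf 1.1.} Let $M$ be a compact K\"ahler manifold and $M_{u}$ its universal
covering. Let $G_{s}(M)$ be the common kernel of all complex upper triangular
representations of $\pi_{1}(M)$. Brudnyi [Br, Th.1.7] proved that the covering
$M_{s}=M_{u}/G_{s}(M)$ is holomorphically convex; the nilpotent case for
projective $M$ is due to Katzarkov [Ka]. Coverings defined by sufficiently
large families of arbitrary linear representations are holomorphically convex
as well ([E], [EKPR], [CCE]).

It is natural to perform these two constructions one after the other. Start
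with a holomorphically convex Galois covering $M'$ of $M$ whose group is linear.
The definition of $M'_{s}$ makes sense although $M'$ is not compact, and one
may ask whether $M'_{s}$ is again holomorphically convex. A positive answer
would carry the theory from linear groups to their solvable extensions, which
are in general not linear. We show that the answer is negative, already for
$2\times 2$ matrices and for a very simple $M'$.

Below $\Di$ is the unit disc, $DG=[G,G]$ and $D^{2}G=D(DG)$. By $T_{2}(\Z)$ we
denote the infinite dihedral group of matrices
$$
\begin{pmatrix}\varepsilon&n\\0&1\end{pmatrix},\qquad \varepsilon=\pm 1,\ \ n\in\Z\ .
$$

\begin{Th}\label{main}
There exist compact curves $C$, $C'$ of genus $\geq 2$, a smooth projective
surface $M$, a generically finite morphism $\mu:M\longrightarrow C\times C'$
and a cycle $Z\subset M$ of four smooth rational curves, contracted by $\mu$,
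with the following property. The group
$$
N:=\Ker\big(\mu_{*}:\pi_{1}(M)\longrightarrow\pi_{1}(C\times C')\big)
$$
has a representation $\rho:N\longrightarrow T_{2}(\Z)$ such that the composite
$$
\Z\cong\pi_{1}(Z)\longrightarrow N\stackrel{\rho}{\longrightarrow}T_{2}(\Z)
$$
is injective.
\end{Th}

The surface $M$ is a desingularization of a branched covering of $C\times C'$
whose Galois group is an elementary abelian $2$-group.

\begin{Cor}\label{cor}
In the notation of Theorem \ref{main} set $M':=M_{u}/N$.

(a) $M'$ is a holomorphically convex Galois covering of $M$. Its group is a
lattice in $PSL_{2}(\R)\times PSL_{2}(\R)$, and in particular is linear.

(b) For every subgroup $H\subset\Ker(\rho)$ the covering $M_{u}/H$ contains an
infinite chain of rational curves and is not holomorphically convex. This
applies to $M'_{s}$ and to the maximal metabelian covering $M_{u}/D^{2}N$ of
$M'$. The latter is a Galois covering of $M$ whose group is an extension of a
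linear group by a metabelian one.

(c) There is a covering $M''\longrightarrow M'$ of degree at most two such that
$M''$ is holomorphically convex and its maximal abelian covering is not.
\end{Cor}

Part (c) should be compared with the compact case, where the maximal abelian
covering is always holomorphically convex because of the Albanese map.

\medskip\noindent
{\bf 1.2.} Shafarevich asked whether $M_{u}$ is holomorphically convex for
every projective manifold $M$. That an infinite chain of compact curves would
prevent this has long been known, see [N], [LR]. Bogomolov and Katzarkov [BK]
proposed to look for such chains in fibred surfaces. The question was answered
in the negative in 2026 by OpenAI [O1]; a fourfold with large fundamental
group and non-Stein universal covering is given in [O2].

In [O1], which is the closest earlier work, the chain is detected in an inverse
limit of finite $2$-groups, shown to be infinite by a weighted
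Golod--Shafarevich inequality. That method gives no bound on the derived
length. The new content of Theorem \ref{main} is that the failure takes place
two abelian steps above a linear covering. Taking $H=\{e\}$ in Corollary
\ref{cor} one also gets a short independent proof of the main theorem of [O1].

The idea of our construction is the following. If $f:\Di\longrightarrow\Di$ is
holomorphic and $f(0)=f'(0)=0$, then by the Schwarz lemma the open sets
$$
\{|y|<|x|\}\quad\mbox{and}\quad\{|f(x)|<|y|\}
$$
cover the bidisc with the origin removed. On the first set $\sqrt{x(x-y)}$ has a
well-defined sign, and on the second so has $\sqrt{y(y-f(x))}$. The two signs
produce an action of the infinite dihedral group on the line. For a suitable
$f$ the four curves $x=0$, $y=x$, $y=0$, $y=f(x)$ are lifts of algebraic curves
in $C\times C'$, and then both square roots exist on $M_{u}$.

\medskip\noindent
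{\bf 1.3.} Our second result shows that two curves are needed in Theorem
\ref{main}.

\begin{Th}\label{one}
Let $M$ be a smooth projective variety, $\mu:M\longrightarrow C$ a nonconstant
morphism to a smooth projective curve, and $N:=\Ker(\mu_{*})$. Let $Z\subset M$
be a connected curve all of whose irreducible components are rational. Then the
image of $\pi_{1}(Z)$ in $\pi_{1}(M)/D^{2}N$ is finite.
\end{Th}

No linearity of $\pi_{1}(M)/D^{2}N$ is assumed here. The proof constructs enough
linear representations of $\pi_{1}(M)$ to detect all elements of infinite order
in this group, and then applies [EKPR].

\begin{Rem}
{\rm We do not decide whether the coverings of a compact K\"ahler manifold
defined by the terms of the derived series are always holomorphically convex.
Nor do we decide whether $M_{u}$ is holomorphically convex when $\pi_{1}(M)$ is
residually solvable as an abstract group. (In [Br] the solvable quotients are
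matrix groups. If $\pi_{1}(M)$ itself is solvable, it is virtually nilpotent by
Delzant's theorem [Dz].) We also do not know whether ``metabelian'' can be
replaced by ``abelian'' in Corollary \ref{cor}(b) for some other linear
covering.}
\end{Rem}

In Section 2 we construct the surface $M$. Section 3 contains the proofs of
Theorem \ref{main} and Corollary \ref{cor}. Theorem \ref{one} is proved in
Section 4, which is independent of Sections 2 and 3.

\section{Triangle Maps and Branched Coverings.}

{\bf 2.1.} We first produce the function $f$. It is a Schwarz triangle map;
equivariant maps of this kind are familiar from the theory of modular
embeddings, see [CW].

\begin{Lm}\label{triangle}
There exist torsion-free cocompact Fuchsian groups $\Gamma\subset\Gamma'$, a
homomorphism $f_{*}:\Gamma\longrightarrow\Gamma'$ and a holomorphic map
$f:\Di\longrightarrow\Di$ such that $f\circ\gamma=f_{*}(\gamma)\circ f$ for all
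$\gamma\in\Gamma$, and
$$
f(x)=x^{2}\phi(x)\quad\mbox{with $\phi$ holomorphic},\quad\phi(0)\neq 0\ .
$$
\end{Lm}

\noindent{\bf Proof.} Consider the tessellation of $\Di$ by hyperbolic triangles
with angles $\pi/2$, $\pi/3$, $\pi/8$, and let $W$ be its reflection group.
Call a vertex {\em special} if the tiles have angle $\pi/8$ at it. The group
$W$ is transitive on special vertices, and we may assume that $0$ is special.

The six tiles around a vertex of angle $\pi/3$ form an equilateral triangle
with angles $\pi/4$ and special vertices. Cut it along an altitude. One half is
a triangle $P'$ with angles $\pi/4$, $\pi/2$, $\pi/8$. Now double $P'$ along the
side joining the vertices with angles $\pi/4$ and $\pi/2$. This gives a triangle
$P$ with angles $\pi/8$, $\pi/2$, $\pi/8$. Both triangles are unions of tiles
and all their acute vertices are special. Move them by elements of $W$ so that
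the angle $\pi/4$ of $P'$ and an angle $\pi/8$ of $P$ lie at $0$. The groups
$W_{P}$ and $W_{P'}$ generated by the reflections in their sides are subgroups
of finite index in $W$.

After reflecting $P'$, if necessary, in a side through $0$, we have a conformal
map $f:P\longrightarrow P'$ with $f(0)=0$ which takes the vertices with angles
$\pi/8$, $\pi/2$, $\pi/8$ to those with angles $\pi/4$, $\pi/2$, $\pi/8$. Send
the reflection in each side of $P$ to the reflection in the corresponding side
of $P'$. Since $4$ divides $8$, this respects the Coxeter relations and defines
a homomorphism $f_{*}:W_{P}\longrightarrow W_{P'}$. By the reflection principle
the formula $f(wx)=f_{*}(w)f(x)$, $x\in P$, $w\in W_{P}$, extends $f$ to a
holomorphic map $\Di\longrightarrow\Di$. It doubles the angle at $0$, so it has
there a zero of order exactly two.

Finally let $\Gamma'\subset W_{P'}$ be a torsion-free orientation preserving
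subgroup of finite index and set $\Gamma:=\Gamma'\cap f_{*}^{-1}(\Gamma')$. This
subgroup of $W_{P}$ has finite index in $W$.\ \ \ $\Box$

\medskip
By the Schwarz lemma
\begin{equation}\label{schwarz}
|f(x)|\leq|x|^{2}<|x|\qquad(0<|x|<1)\ .
\end{equation}

\noindent{\bf 2.2.} Set $C:=\Di/\Gamma$, $C':=\Di/\Gamma'$, $Y:=C\times C'$. Let
$q:\Di^{2}\longrightarrow Y$ be the universal covering and $p:=q(0,0)$. Consider
on $\Di^{2}$ the functions
$$
\ell_{1}=x,\qquad\ell_{2}=x-y,\qquad\ell_{3}=y,\qquad\ell_{4}=y-f(x)\ ,
$$
and let $L_{i}$ be the zero set of $\ell_{i}$. The images $D_{i}:=q(L_{i})$ are
smooth algebraic curves through $p$. Indeed, $D_{1}$ and $D_{3}$ are fibres of
the projections, while $D_{2}$ and $D_{4}$ are the graphs of the maps
$C\longrightarrow C'$ induced by the identity and by $f$. As $\Gamma$ and
$\Gamma'$ act freely, $L_{i}$ is a connected component of $q^{-1}(D_{i})$.
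Hence:

\smallskip
{\bf (A)} {\em Near any point of $\Di^{2}$ the function $\ell_{i}$ is either
invertible or a local equation of $q^{-1}(D_{i})$.}

\smallskip
Let $U\subset\Di^{2}$ be a small bidisc centred at the origin. We take it so
small that $q|_{U}$ is injective, $q^{-1}(D_{i})\cap U=L_{i}\cap U$, and the
curves $L_{i}$ meet in $U$ only at the origin. Put
\begin{equation}\label{sigma}
\Sigma:=\{(a,b,c,d)\in\Co^{4}:\ (a^{2},c^{2})\in U,\ \ b^{2}=a^{2}-c^{2},\ \
d^{2}=c^{2}-f(a^{2})\}\ .
\end{equation}
The map $(x,y)=(a^{2},c^{2})$ exhibits $\Sigma$ as the branched covering of $U$
obtained by extracting the square roots $a,b,c,d$ of
$\ell_{1},\ell_{2},\ell_{3},\ell_{4}$.

\begin{Lm}\label{cusp}
The surface $\Sigma$ is irreducible, normal, and smooth away from the origin.
It has a desingularization, obtained by blowing up points, whose exceptional
curve is a cycle of four smooth rational curves.
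\end{Lm}

\noindent{\bf Proof.} The $L_{i}$ are smooth and pairwise disjoint in
$U\setminus\{0\}$, so $\Sigma\setminus\{0\}$ is smooth. Small loops around the
$L_{i}$ generate the group $(\Z/2)^{4}$ of the covering, so $\Sigma$ is
irreducible. It is a complete intersection with an isolated singularity, hence
normal.

Blow up the origin. The exceptional divisor is the reduced curve
$$
\{b^{2}=a^{2}-c^{2},\ d^{2}=c^{2}\}\subset\mathbb{P}^{3}\ .
$$
It consists of two smooth conics, which meet at the two points $(1:\pm 1:0:0)$.
At a smooth point of this Cartier divisor the blown up surface is smooth. In the
chart $(b,c,d)=a(b',c',d')$ the surface is given by
$$
b'^{2}=1-c'^{2},\qquad d'^{2}=c'^{2}-a^{2}\phi(a^{2})\ .
$$
Since $\phi(0)\neq 0$, the two remaining points are ordinary double points.
Blowing up each of them gives a smooth rational curve which meets the two
conics at distinct points. We obtain a cycle of length four.\ \ \ $\Box$

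\medskip\noindent
{\bf 2.3.} We now define $M$ by the usual device of adjoining square roots of
local equations.

\begin{Lm}\label{surface}
For $U$ small enough there are a smooth connected projective surface $M$ and a
generically finite morphism $\mu:M\longrightarrow Y$ such that

(1) the pullback of a local equation of any $D_{i}$ is, locally on $M$, the
square of a holomorphic function;

(2) some connected component $V$ of $\mu^{-1}(q(U))$ is the desingularization
of $\Sigma$ from Lemma \ref{cusp}, and $\mu=q(a^{2},c^{2})$ on $V$.
\end{Lm}

\noindent{\bf Proof.} A line bundle on a projective variety is trivial on a
Zariski neighbourhood of any two points. Therefore for each $i$ there are
finitely many rational functions $g_{ij}$ on $Y$ such that all of them are
local equations of $D_{i}$ at $p$, and at every point of $Y$ at least one of
them is a local equation of $D_{i}$. Let $Y_{1}$ be the normalization of $Y$ in
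the field generated by all the $\sqrt{g_{ij}}$.

Shrink $U$ so that $g_{ij}\circ q$ equals $\ell_{i}$ times an invertible
function on $U$. Invertible functions on $U$ are squares. So over
$U\setminus\bigcup L_{i}$ each connected component of the covering $Y_{1}$ is
isomorphic to the covering given by $\Sigma$. Since $Y_{1}$ and $\Sigma$ are
normal, each connected component of the preimage of $q(U)$ in $Y_{1}$ is
isomorphic to $\Sigma$. Let $M$ be a projective desingularization of $Y_{1}$
which over these components is the one of Lemma \ref{cusp}. This gives (2).

The function $\sqrt{g_{ij}}$ is rational on $M$ and is regular wherever its
square is. Two local equations of $D_{i}$ differ by an invertible factor, which
is locally a square. This gives (1).\ \ \ $\Box$

\medskip
We denote by $Z\subset V$ the exceptional cycle. Thus $\mu(Z)=p$.

\section{Proofs of Theorem \ref{main} and Corollary \ref{cor}.}

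{\bf 3.1.} Fix a connected component $\widetilde Z$ of the preimage of $Z$ in
$M_{u}$. We regard $\pi_{1}(M)$ as the group of covering transformations of
$M_{u}$, and identify the image of $\pi_{1}(Z)$ with the stabilizer of
$\widetilde Z$. Lift $\mu$ to a holomorphic map
$$
(x,y):M_{u}\longrightarrow\Di^{2}
$$
which takes $\widetilde Z$ to the origin. The functions $x$ and $y$ are
$N$-invariant.

By (A) and Lemma \ref{surface}(1) each $\ell_{i}(x,y)$ is locally a square on
$M_{u}$. It is not identically zero, so its local square roots form a two-sheeted
unbranched covering of $M_{u}$. This covering is trivial. Consequently there are
holomorphic functions $u$, $v$ on $M_{u}$ with
\begin{equation}\label{roots}
u^{2}=x(x-y),\qquad v^{2}=y(y-f(x))\ .
\end{equation}
Define a continuous function $\psi:M_{u}\longrightarrow\Co$ by
\begin{equation}\label{psi}
\psi:=\re(u\overline{x})+i\,\re(v\overline{y})\ ,
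\end{equation}
and let $E\subset M_{u}$ be the analytic set $\{x=y=0\}$.

\begin{Lm}\label{sign}
We have $\re\psi\neq 0$ where $|y|<|x|$, and $\im\psi\neq 0$ where
$|f(x)|<|y|$. In particular, $\psi$ has no zeros outside $E$.
\end{Lm}

\noindent{\bf Proof.} If $|y|<|x|$, then
$(u\overline{x})^{2}=|x|^{4}(1-y/x)$ has positive real part, so
$u\overline{x}$ is not purely imaginary. If $|f(x)|<|y|$, the same applies to
$(v\overline{y})^{2}=|y|^{4}(1-f(x)/y)$. By (\ref{schwarz}) one of the two
inequalities holds at every point outside $E$.\ \ \ $\Box$

\begin{Lm}\label{arg}
There is a continuous function $\theta:M_{u}\setminus E\longrightarrow\R$ with
$\psi=|\psi|e^{i\theta}$.
\end{Lm}

\noindent{\bf Proof.} Since $M_{u}$ is simply connected,
$\pi_{1}(M_{u}\setminus E)$ is normally generated by the boundaries of
arbitrarily small holomorphic discs which meet $E$ only at their centres. It
suffices to show that $\psi$ has winding number zero along such a boundary.

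Let $k$ and $l$ be the orders of vanishing of $x$ and $y$ at the centre of the
disc. They are positive and not both infinite. If $l>k$, then $|y|<|x|$ on a
small punctured disc. If $l\leq k$, then $l$ is finite and $f(x)$ vanishes to
order $2k>l$, so $|f(x)|<|y|$ on a small punctured disc. By Lemma \ref{sign},
in either case $\psi$ maps the punctured disc into an open half-plane not
containing $0$. So the winding number is zero.\ \ \ $\Box$

\medskip\noindent
{\bf 3.2. Proof of Theorem \ref{main}.} Let $g\in N$. It preserves $x$, $y$ and
$E$, so by (\ref{roots}) we have $u\circ g=\pm u$ and $v\circ g=\pm v$. Thus
$\psi\circ g$ is one of $\pm\psi$, $\pm\overline{\psi}$. The set
$M_{u}\setminus E$ is connected, hence
\begin{equation}\label{affine}
\theta\circ g=\varepsilon(g)\,\theta+\pi\, n(g),\qquad
\varepsilon(g)=\pm 1,\quad n(g)\in\Z\ .
\end{equation}
Here $\varepsilon(g)$ and $n(g)$ are uniquely determined, because $\theta$ is
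not constant (as we shall see in a moment). Applying (\ref{affine}) twice we find
$\varepsilon(gh)=\varepsilon(g)\varepsilon(h)$ and
$n(gh)=\varepsilon(g)n(h)+n(g)$. Therefore
$$
\rho(g):=\begin{pmatrix}\varepsilon(g)&n(g)\\0&1\end{pmatrix}
$$
is a representation of $N$ in $T_{2}(\Z)$. It remains to compute it on
$\pi_{1}(Z)$.

Let $\widetilde V$ be the connected component of the preimage of $V$ which
contains $\widetilde Z$. By uniqueness of lifts, $x=a^{2}$ and $y=c^{2}$ on
$\widetilde V$. From (\ref{sigma}) and (\ref{roots}) we get $u=\pm ab$ and
$v=\pm cd$ on $\widetilde V$, and we may assume that both signs are $+$. So
$\psi|_{\widetilde V}$ is the pullback of the function
$$
\psi_{0}=\re(ab\,\overline{a}^{2})+i\,\re(cd\,\overline{c}^{2})
$$
on $V$. We shall find a loop in $V\setminus Z=\Sigma\setminus\{0\}$ along which
$\psi_{0}$ winds once around $0$.

Fix a small real $a>0$ and put $x_{0}=a^{2}$. Then $0<|f(x_{0})|<x_{0}$. Choose
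a path $y(t)$, $0\leq t\leq 1$, such that
$$
y(0)=f(x_{0}),\qquad y(1)=x_{0},\qquad|f(x_{0})|<|y(t)|<x_{0}\ \ \mbox{for}\ \ 0<t<1\ .
$$
Choose continuous square roots $b(t)$, $c(t)$, $d(t)$ of $x_{0}-y(t)$, $y(t)$,
$y(t)-f(x_{0})$, respectively. Note that $b(1)=0$ and $d(0)=0$. Hence the four
paths
$$
\begin{array}{lll}
(a,\ b(t),\ c(t),\ d(t)),&&t\ \mbox{from}\ 0\ \mbox{to}\ 1,\\
(a,\ -b(t),\ c(t),\ d(t)),&&t\ \mbox{from}\ 1\ \mbox{to}\ 0,\\
(a,\ -b(t),\ c(t),\ -d(t)),&&t\ \mbox{from}\ 0\ \mbox{to}\ 1,\\
(a,\ b(t),\ c(t),\ -d(t)),&&t\ \mbox{from}\ 1\ \mbox{to}\ 0,
\end{array}
$$
make up a loop $\lambda$ in $\Sigma\setminus\{0\}$. By Lemma \ref{sign}, on the
first path $\re\psi_{0}$ vanishes only at $t=1$ and $\im\psi_{0}$ only at $t=0$.
So $\psi_{0}$ crosses one quadrant from the real axis to the imaginary axis.
Changing the sign of $b$ changes that of $\re\psi_{0}$, and changing the sign
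of $d$ changes that of $\im\psi_{0}$. Thus along $\lambda$ the function
$\psi_{0}$ crosses the four quadrants in turn, and its winding number is $\pm 1$.
In particular $\theta$ is not constant.

As $a\to 0$, the loop $\lambda$ shrinks to the origin of $\Sigma$. The map
$V\longrightarrow\Sigma$ is proper, so for small $a$ the loop lies in a
neighbourhood of $Z$ which deformation retracts onto $Z$. Lift $\lambda$ to a
path in the corresponding neighbourhood of $\widetilde Z$. The lift joins a
point $z$ to $g(z)$, where $g$ belongs to the image of $\pi_{1}(Z)$. This $g$
preserves $\widetilde V$, hence preserves $u$, $v$ and $\psi$, and
$\theta(g(z))-\theta(z)=\pm 2\pi$. Therefore
$$
\rho(g)=\begin{pmatrix}1&\pm 2\\0&1\end{pmatrix}.
$$
This matrix has infinite order. Since $\pi_{1}(Z)\cong\Z$, the homomorphism
$\pi_{1}(Z)\longrightarrow T_{2}(\Z)$ is injective.\ \ \ $\Box$

\medskip\noindent
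{\bf 3.3. Proof of Corollary \ref{cor}.} (a) The manifold $M'$ is a connected
component of $M\times_{Y}\Di^{2}$. So it maps properly to the Stein manifold
$\Di^{2}$ and is holomorphically convex. Its covering group is the image of
$\mu_{*}$, which has finite index in $\Gamma\times\Gamma'$ because $\mu$ is
surjective.

(b) By Theorem \ref{main} the curve $\widetilde Z$ is the universal covering of
$Z$, that is, an infinite chain of rational curves, and its stabilizer meets
$H$ trivially. So $\widetilde Z$ maps isomorphically onto a connected component
of the preimage of $Z$ in $M_{u}/H$. This component is closed and noncompact. A
holomorphic function on $M_{u}/H$ is constant on each of its rational curves,
hence on the whole chain. Thus the holomorphic hull of a point of the chain is
not compact. Finally, $T_{2}(\Z)$ is triangular and metabelian, so
$\Ker(\rho)$ contains $G_{s}(M')$ and $D^{2}N$.

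(c) Put $M'':=M_{u}/\Ker(\varepsilon)$. It is proper over $\Di^{2}$, hence
holomorphically convex. The group $\rho(\Ker(\varepsilon))$ is abelian, so (b)
applies to $H=D(\Ker(\varepsilon))$.\ \ \ $\Box$

\begin{Rem}
{\rm The functions $u$ and $v$ involve only one lift $L_{i}$ of each curve
$D_{i}$. This is why $\rho$ is defined on $N$ only. By statement (B) of Section
4.3, it does not extend to a linear representation of any subgroup of finite
index in $\pi_{1}(M)$.}
\end{Rem}

\section{Proof of Theorem \ref{one}.}

{\bf 4.1.} We start with a lemma on algebraic tori. It is of the same kind as
the results of Bergman and Roseblade on invariant ideals of abelian group rings,
see [Ro]. We deduce it from two standard facts.

\begin{itemize}
\item An irreducible closed subvariety of an algebraic torus whose stabilizer
under translations is finite is of logarithmic general type ([I1], [No]).
\item A variety of logarithmic general type has a finite automorphism group
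([I2, Ch.11]).
\end{itemize}

\begin{Lm}\label{torus}
Let a group $\Lambda$ act on a finitely generated abelian group $A$ so that
$A\otimes\Q$ is completely reducible. Then every nonempty $\Lambda$-invariant
Zariski closed subset $X$ of $T:=\Hom(A,\Co^{*})$ contains a finite orbit.
\end{Lm}

\noindent{\bf Proof.} Complete reducibility is preserved on passing to a
subgroup of finite index. So we may assume that $X$ is irreducible. Let $S$ be
the identity component of the group $\{t\in T:\ tX=X\}$. It is
$\Lambda$-invariant, and $X/S\subset T/S$ has finite stabilizer. By the facts
just quoted, $\Lambda$ acts on $X/S$ through a finite group.

Let $A_{1}\subset A$ be the annihilator of $S$. By complete reducibility there
is an invariant subgroup $A_{2}\subset A$ such that $A_{1}\cap A_{2}=0$ and
$A_{1}+A_{2}$ has finite index. The annihilator $S'\subset T$ of $A_{2}$ is
invariant and maps onto $T/S$ with finite kernel. Since $X=SX$, the set
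$X\cap S'$ is nonempty. It is invariant and maps to $X/S$ with finite fibres, so
each of its points has a finite orbit.\ \ \ $\Box$

\medskip\noindent
{\bf 4.2.} Let $M$ and $\mu$ be as in Theorem \ref{one} and write
$G:=\pi_{1}(M)$. Let $F$ be a connected component of a general fibre of $\mu$,
and let $K\subset N$ be the image of $\pi_{1}(F)$ in $G$. Then $K$ is a finitely
generated normal subgroup of $G$, and $\Lambda:=G/K$ is the orbifold fundamental
group of the base of the Stein factorization of $\mu$ (see [CKO]).

\begin{Prop}\label{detect}
If $g\in G$ has infinite order modulo $D^{2}K$, then it has infinite order in
some finite-dimensional complex representation of $G$.
\end{Prop}

\noindent{\bf Proof.} Representations of a subgroup of finite index can be
induced to $G$. So at any stage we may replace $G$ by a subgroup of finite index
containing $K$, replacing $M$ by the corresponding covering and $g$ by a power.
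In particular we may assume that either $\Lambda$ is trivial, or
$\Lambda=\pi_{1}(B)$ for a curve $B$ of genus $\geq 1$ and
$G\longrightarrow\Lambda$ is induced by a morphism $M\longrightarrow B$ with
general fibre $F$.

Put $A:=K/DK$. The $\Lambda$-module $A\otimes\Q$ is a quotient of the monodromy
representation on $H_{1}(F,\Q)$. It is completely reducible by Deligne's
semisimplicity theorem [De, Th.4.2.6].

\smallskip
{\em Step 1. We may assume that $G/DK=A\rtimes\Lambda$.} Only the case
$\Lambda=\pi_{1}(B)$ needs an argument. The class $e\in H^{2}(\Lambda,A)$ of the
extension $G/DK$ pulls back to zero on $G$. Take a smooth projective curve
$B_{1}$ with a morphism to $M$ such that $B_{1}\longrightarrow B$ is onto. The
trace shows that
$H^{2}(B,A\otimes\Q)\longrightarrow H^{2}(B_{1},A\otimes\Q)$ is injective, and
this map factors through $H^{2}(G,A\otimes\Q)$. Hence $ke=0$ for some $k\geq 1$.

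Let $A_{t}$ be the torsion subgroup of $A$ and $\overline{A}:=A/A_{t}$. The image
of $e$ in $H^{2}(\Lambda,\overline{A})$ is the Bockstein of a class in
$H^{1}(\Lambda,\overline{A}/k\overline{A})$. Such a class vanishes on a subgroup
of finite index, and on that subgroup $e$ comes from a class with coefficients
in $A_{t}$. Pass to a further subgroup which acts trivially on $A_{t}$, and then
to a subgroup of index $|A_{t}|$ in it. The last restriction multiplies $H^{2}$
by the index, so $e$ becomes zero.

\smallskip
The natural map from $A\rtimes\Lambda$ to the linear group
$(\overline{A}\rtimes GL(\overline{A}))\times\Lambda$ has finite kernel. So the
proposition holds if $g$ has infinite order modulo $DK$. From now on we may
assume that $g\in DK$.

\smallskip
{\em Step 2. We may assume that there is a finite-dimensional $G/DK$-module $V$
such that the class of $g\otimes v$ in $H_{1}(K,V)$ is nonzero for some
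$v\in V$.} Let $R:=\Co[A]$. By Step 1 it is a $G/DK$-module, on which $A$ acts by
multiplication and $\Lambda$ by ring automorphisms. By Shapiro's lemma
$$
H_{1}(K,R)=(DK/D^{2}K)\otimes\Co\ ,
$$
and $g$ defines a nonzero element of this $R$-module. Compute the homology of $K$
from a free resolution $P_{*}$ of $\Z$ with $P_{1}$ finitely generated, and let
$$
\mathcal{C}:=\mathrm{Coker}\,(P_{2}\otimes_{K}R\longrightarrow P_{1}\otimes_{K}R)\ .
$$
This is a finitely generated $R$-module which contains $H_{1}(K,R)$. For every
ideal $I\subset R$ we have likewise
$H_{1}(K,R/I)\subset\mathcal{C}/I\mathcal{C}$.

Conjugation by $G$ acts on $H_{1}(K,R)$ semilinearly. So the support of the
submodule generated by all conjugates of $g$ is a nonempty closed
$\Lambda$-invariant subset of $\Hom(A,\Co^{*})$. By Lemma \ref{torus} it contains
a maximal ideal $\m$ with finite orbit. Replacing $g$ by a conjugate, we may
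assume that $g\neq 0$ in the localization $\mathcal{C}_{\m}$. Passing to a
subgroup of finite index, we may assume that $\m$ is invariant. By Krull's
intersection theorem $g\notin\m^{r}\mathcal{C}$ for some $r$. Then $V:=R/\m^{r}$
and $v=1$ have the required property.

\smallskip
{\em Step 3. Construction of the representation.} The space $L:=H_{1}(K,V)$ is a
finite-dimensional $\Lambda$-module. Consider the $G/DK$-module $W:=\Hom(V,L)$.
Since $K$ acts trivially on $L$,
$$
H^{1}(K,W)=\Hom(H_{1}(K,V),L)=\Hom(L,L)\ .
$$
Let $\kappa$ be the class corresponding to the identity. It is
$\Lambda$-invariant. As $DK$ acts trivially on $W$, the value $\kappa(g)\in W$
does not depend on the choice of a cocycle. It is the map $v\mapsto[g\otimes v]$,
which is nonzero by Step 2.

The obstruction to extending $\kappa$ to $G$ is its transgression in
$H^{2}(\Lambda,W_{0})$, where $W_{0}:=W^{K}$. If $\Lambda$ is trivial, there is
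no obstruction and we put $W':=W$. Otherwise we remove the obstruction by
enlarging $W$. Choose a surjection $\Lambda\longrightarrow\Z$, and let a
generator of $\Z$ act on a space $J$ by one unipotent Jordan block of size
greater than $\dim W_{0}$. Let $j\in J$ be a nonzero fixed vector. Every nonzero
submodule of $J$ contains $j$, so every homomorphism of $\Lambda$-modules
$J\longrightarrow W_{0}^{*}$ kills $j$. Dually, the embedding
$$
W_{0}\longrightarrow W_{0}\otimes J,\qquad w\mapsto w\otimes j\ ,
$$
induces the zero map on coinvariants. By Poincar\'e duality for $B$ it induces
the zero map on $H^{2}(\Lambda,\cdot)$. Let $W'$ be the pushout of $W$ and
$W_{0}\otimes J$ over $W_{0}$. It is a finite-dimensional $G/DK$-module
containing $W$. By naturality, the image of $\kappa$ in $H^{1}(K,W')$ has zero
transgression.

In both cases we obtain a cocycle $\beta:G\longrightarrow W'$ with
$\beta(g)=\kappa(g)\neq 0$. In the affine action of $G$ on $W'$ defined by
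$\beta$, the element $g$ is a nontrivial translation. This action is a linear
representation of dimension $\dim W'+1$ in which $g$ has infinite
order.\ \ \ $\Box$

\medskip\noindent
{\bf 4.3. Proof of Theorem \ref{one}.} We use the linear Shafarevich theorem
[EKPR, Th.1] in the following form. Let $M$ be smooth projective and $n\geq 1$.
Consider all representations of $\pi_{1}(M)$ in $GL_{n}$ over finitely generated
commutative $\Co$-algebras. Then the covering of $M$ defined by their common
kernel is holomorphically convex.

In this covering a connected component of the preimage of $Z$ is a closed
connected union of compact rational curves. All holomorphic functions are
constant on it, so it is compact. Hence:

\smallskip
{\bf (B)} {\em If $Z$ is a connected curve with rational components in a smooth
projective variety $M$, then $\pi_{1}(Z)$ has finite image in every
finite-dimensional complex representation of $\pi_{1}(M)$.}

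\smallskip
Let $H$ be the image of $\pi_{1}(Z)$ in $G/D^{2}K$. It is finitely generated, and
by (B) and Proposition \ref{detect} it is a torsion group. Since $\Lambda$ is
virtually torsion-free, the image of $H$ in $\Lambda$ is finite. So
$H\cap(K/D^{2}K)$ has finite index in $H$. It is a finitely generated solvable
torsion group and is therefore finite. Thus $H$ is finite. Finally, $K\subset N$
implies that $G/D^{2}N$ is a quotient of $G/D^{2}K$, and the theorem
follows.\ \ \ $\Box$

\begin{thebibliography}{EKPR}

\bibitem[BK]{BK} F. Bogomolov and L. Katzarkov, Complex projective surfaces and
infinite groups. Geom. Funct. Anal. 8 (1998), 243--272.

\bibitem[Br]{Br} A. Brudnyi, Solvable matrix representations of K\"ahler groups.
arXiv:math/9911080.

\bibitem[CCE]{CCE} F. Campana, B. Claudon and P. Eyssidieux, Repr\'esentations
lin\'eaires des groupes k\"ahl\'eriens: factorisations et conjecture de
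Shafarevich lin\'eaire. Compos. Math. 151 (2015), 351--376.

\bibitem[CKO]{CKO} F. Catanese, J. Keum and K. Oguiso, Some remarks on the
universal cover of an open K3 surface. Math. Ann. 325 (2003), 279--286.

\bibitem[CW]{CW} P. Cohen and J. Wolfart, Modular embeddings for some
non-arithmetic Fuchsian groups. Acta Arith. 56 (1990), 93--110.

\bibitem[De]{De} P. Deligne, Th\'eorie de Hodge II. Publ. Math. IHES 40 (1971),
5--57.

\bibitem[Dz]{Dz} T. Delzant, L'invariant de Bieri--Neumann--Strebel des groupes
fondamentaux des vari\'et\'es k\"ahl\'eriennes. Math. Ann. 348 (2010), 119--125.

\bibitem[E]{E} P. Eyssidieux, Sur la convexit\'e holomorphe des rev\^etements
lin\'eaires r\'eductifs d'une vari\'et\'e projective alg\'ebrique complexe.
Invent. Math. 156 (2004), 503--564.

\bibitem[EKPR]{EKPR} P. Eyssidieux, L. Katzarkov, T. Pantev and M. Ramachandran,
Linear Shafarevich conjecture. Ann. of Math. 176 (2012), 1545--1581.

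\bibitem[I1]{I1} S. Iitaka, Logarithmic forms of algebraic varieties. J. Fac.
Sci. Univ. Tokyo Sect. IA Math. 23 (1976), 525--544.

\bibitem[I2]{I2} S. Iitaka, Algebraic Geometry. Graduate Texts in Math. 76,
Springer, 1982.

\bibitem[Ka]{Ka} L. Katzarkov, Nilpotent groups and universal coverings of smooth
projective varieties. J. Differential Geom. 45 (1997), 336--348.

\bibitem[LR]{LR} B. Lasell and M. Ramachandran, Observations on harmonic maps and
singular varieties. Ann. Sci. \'Ecole Norm. Sup. 29 (1996), 135--148.

\bibitem[N]{N} T. Napier, Convexity properties of coverings of smooth projective
varieties. Math. Ann. 286 (1990), 433--479.

\bibitem[No]{No} J. Noguchi, Lemma on logarithmic derivatives and holomorphic
curves in algebraic varieties. Nagoya Math. J. 83 (1981), 213--233.

\bibitem[O1]{O1} OpenAI, A surface counterexample to Shafarevich holomorphic
convexity. Preprint, September 2026, github.com/openai/math.

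\bibitem[O2]{O2} OpenAI, A projective fourfold with large fundamental group and
non-Stein universal cover. Preprint, October 2026, github.com/openai/math.

\bibitem[Ro]{Ro} J. E. Roseblade, Prime ideals in group rings of polycyclic
groups. Proc. London Math. Soc. 36 (1978), 385--447.

\end{thebibliography}
\end{document}
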